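# Non-affine Stein surfaces and the Levi problem in rigid geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every complete non-trivially valued non-Archimedean field we construct a smooth rational surface that has no non-constant regular function and whose analytification is Stein. This settles negatively the question whether Stein implies affine in rigid geometry, and it disproves a published theorem asserting that it does for surfaces. The main tool is a solution of the Levi problem for open subsets of projective varieties, in all dimensions. Over fields such as $\mathbb C_p$ we then classify the normal quasi-projective surfaces that are Stein.

## 1. Introduction

Let $K$ be a complete non-trivially valued non-Archimedean field, with valuation ring $K^\circ$, maximal ideal $\mathfrak m$ and residue field $k$. Put $\Gamma=\mathbb Q\cdot\log|K^\times|$. Analytic spaces are Berkovich spaces.

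A space without boundary is *Stein* if it is a union of affinoid domains $V_n\subset\operatorname{Int}V_{n+1}$ such that the maps $\mathcal O(V_{n+1})\to\mathcal O(V_n)$ have dense image [Ki]. For open subsets of projective varieties this is equivalent to admitting a closed embedding in an affine space [Lü]. The property is insensitive to extension of $K$ [MP1].

### Previous results

Over $\mathbb C$, the universal vector extension of an elliptic curve is Stein but has only constant regular functions (Serre; see [Ha, VI.3.2]). Neeman [Ne] derived from it a quasi-affine Stein threefold that is not affine.

Over $K$ this example disappears. Using the uniformization in [M1], Maculan [M2] proved that analytic functions on an algebraic group are constant whenever its regular functions are. Hence Stein algebraic groups are affine.

The strongest general statements in the literature are those of Maculan and Poineau [MP2]:

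1. algebraic sections of a vector bundle on a variety are dense in the analytic sections;
2. a Stein variety is quasi-affine;
3. a Stein surface is affine.

They leave open whether Stein varieties of higher dimension are affine. We show that **statements 1–3 are false**. Section 2 gives a short counterexample to statement 1, on which the other two rest. The theorem of [M2] has an independent proof and is not contradicted.

### New results

**Theorem A.** *Let $a_1,\dots,a_9\in K^\times$ be multiplicatively independent, with $|a_1\cdots a_9|\ne1$. Let $S$ be the blow-up of $\mathbb P^2$ at the points*
$$[0:1:a_i]\ (i=1,2,3),\qquad[a_i:0:1]\ (i=4,5,6),\qquad[1:a_i:0]\ (i=7,8,9).$$
*Let $D$ be the strict transform of the triangle $xyz=0$, and let $X=S\setminus D$. Then $\mathcal O(X)=K$, and $X^{\rm an}$ is Stein.*

Such $a_i$ exist in every $K$, because $K$ is uncountable. Over $\mathbb Q_p$ one can take nine distinct primes, one of which is $p$.

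**Corollary.** *Over every $K$ there exist:*

1. *a smooth quasi-affine Stein threefold that is not affine;*
2. *two smooth varieties of positive dimension with isomorphic analytifications, one affine and the other without non-constant regular functions.*

Theorem A rests on an analogue of Grauert's solution of the Levi problem [Gr], of which I know no earlier non-Archimedean version. Piecewise linear (PL) and strictly plurisubharmonic (psh) functions are defined in Section 3. An *exhaustion* is a continuous real function with compact sublevel sets.

**Theorem B.** *Let $S$ be a projective variety over $K$ and let $\Omega\subset S^{\rm an}$ be open. The following are equivalent.*

- *(a) $\Omega$ is Stein.*
- *(b) $\Omega$ has a strictly psh PL exhaustion.*
- *(c) $\Omega$ contains no complete algebraic curve, and it has a PL exhaustion that is strictly psh outside a compact set.*

To state the classification, let $K$ be algebraically closed and let $X$ be a normal quasi-projective surface. Write $X=S\setminus D$, where $S$ is normal and projective, and $D$ is a simple normal crossings divisor in the smooth locus of $S$. We arrange that any two components $D_i$ meet at most once.

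By the Perron–Frobenius theorem, each connected component $\Delta$ of $D$ is the support of an effective divisor $F$ such that the numbers $F\cdot D_i$, for $D_i\subset\Delta$, are all positive, all zero, or all negative. We call $\Delta$ *positive*, *null* or *negative* accordingly. In the null case $F$ is unique up to scaling.

Assume that $\dim_{\mathbb Q}\Gamma=1$, or that all the $D_i$ have good reduction. If $\Delta$ is null, each $\mathcal O(F)|_{D_i}$ then has a flat metric $\|\cdot\|_i$, unique up to a constant (Section 3). At the node $p_{ij}=D_i\cap D_j$ put
$$c_{ij}=\log\big(\|\cdot\|_j/\|\cdot\|_i\big)(p_{ij}).$$
This cochain defines a class $\kappa(\Delta)$ in the first real cohomology group of the dual graph of $\Delta$. It is the obstruction to a flat metric on $\mathcal O(F)|_\Delta$.

**Theorem C.** *Keep these assumptions.*

1. *$X^{\rm an}$ is Stein if and only if $X$ contains no complete curve and one of the following holds:*
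   - *$D$ is connected and positive. In this case $X$ is affine.*
   - *Every connected component of $D$ is null with $\kappa\neq0$. In this case $\mathcal O(X)=K$.*
2. *Suppose that every connected component of $D$ is negative, or null with $\kappa=0$, and that $X$ contains only finitely many complete curves. Then $\mathcal O(X^{\rm an})=K$.*

After base change, Theorem C applies to all normal quasi-projective surfaces over $\mathbb C_p$ or over a discretely valued field (normalizing again if necessary). Over these fields it answers the rigid analogue of Hartshorne's problem on Stein complements of curves [Ha, VI.3.4]; see [CFSTZ] for recent work on the complex problem. It also shows that statement 3 is correct when the dual graph of $D$ has no cycle. I do not treat boundary curves of bad reduction when $\dim_{\mathbb Q}\Gamma>1$. Theorems A and B have no such restriction.

For example, take the first nine primes as the $a_i$. The resulting surface over $\mathbb Q$ is Stein over $\mathbb Q_p$ for $p\le23$, and has only constant analytic functions for $p>23$.

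**Origin of the ideas.** Over $\mathbb C$, Ueda [Ue] and Koike [Ko] constructed strictly psh functions near cycles of curves with non-unitary normal bundle. Section 5 is a piecewise linear counterpart, for arbitrary dual graphs. The example was also suggested by the $q$-Riemann–Hilbert correspondence, which identifies $q$-Painlevé surfaces analytically with affine surfaces [JR].

## 2. An elementary failure of density

Fix $q\in K$ with $0<|q|<1$. Let $Y$ be obtained from $\mathbb A^1\times\mathbb P^1$ by identifying $(z,0)$ with $(qz,\infty)$. It is the total space of a line bundle on the nodal cubic. Glue the trivial bundle of rank two along this identification by
$$A(z)=\begin{pmatrix}1+z^2&z\\ z&1\end{pmatrix}\in SL_2(K[z]).$$
Functions on $\mathbb A^1\times\mathbb P^1$ depend only on $z$. So the algebraic (respectively analytic) sections of the glued bundle are the polynomial (respectively entire) solutions of
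$$v(z)=A(z)v(qz).$$

Since $A(0)$ is the identity, the product $A(z)A(qz)A(q^2z)\cdots$ converges to an entire matrix of determinant one. Its columns are solutions. On the other hand, for $v=(a,b)$ the equation reads
$$z\,a(qz)=b(z)-b(qz),\qquad z\,b(z)=a(z)-a(qz).$$
A non-zero polynomial solution would satisfy $\deg a<\deg b<\deg a$. The bundle is therefore analytically trivial and has no non-zero algebraic section. This contradicts statement 1.

*Remark.* In [MP2], statement 1 is deduced from a density theorem for formal completions of models, which also fails. Take $K=\mathbb C((t))$, and let $U$ be the universal vector extension of a complex elliptic curve $E$. Let $M$ be a non-trivial line bundle on $E\times K^\circ$ that is trivial modulo $t$. Since $H^1(U,\mathcal O)=0$, it becomes trivial on the $t$-adic completion of $U\times K^\circ$. But it has no non-zero section on $U_K$, because the direct image of $\mathcal O_U$ on $E$ is a union of iterated extensions of $\mathcal O_E$.

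## 3. Piecewise linear functions and curvature

Let $S$ be a reduced projective $K$-scheme. A *model* is a flat projective $K^\circ$-scheme $\mathcal S$ with generic fibre $S$. We use the following standard facts [BL, BE].

- Blow-ups of a given model along finitely generated vertical ideals are cofinal among models. Every line bundle extends to some model.
- The reduction map $\operatorname{sp}:S^{\rm an}\to\mathcal S_k$ is surjective, and preimages of closed sets are open.
- A compact strictly analytic domain is the preimage of an open set in a suitable model. A function bounded by $1$ on it extends to the formal completion of that open set, after a further blow-up.

A $\mathbb Q$-Cartier divisor $\mathcal E$ on a model, with generic fibre $E$, defines the function $g_{\mathcal E}=-\log|\text{local equation}|$. We call it a *Green function of $E$*. If $E$ is effective, it is bounded below and tends to $+\infty$ along $E$. If $E=0$, it is called a *model function*.

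Model functions form a dense $\mathbb Q$-subspace of $C^0(S^{\rm an})$ that contains $\Gamma$ and is stable under maxima. Near a $K$-point a model function is constant, with value in $\Gamma$. A function on an open set is *PL* if it is locally a model function.

Suppose $E$ is effective or zero. After clearing denominators and blowing up $\mathcal O(-\mathcal E)+\mathcal O$, we can write
$$\mathcal E=\mathcal E^+-\mathcal E^-,$$
where the $\mathcal E^\pm$ are effective, have disjoint supports, and have Green functions $\max(\pm g_{\mathcal E},0)$.

Write $\langle x\rangle$ for the closure of $\operatorname{sp}(x)$ in $\mathcal S_k$. If $\mathcal H$ is effective, then $\langle x\rangle\subset\operatorname{Supp}\mathcal H$ exactly when $g_{\mathcal H}(x)>0$.

For $\mathbb Q$-line bundles on models, say that $\mathcal M\ge\mathcal N$ *at $x$* if $\mathcal M-\mathcal N$ is nef on $\langle x\rangle$ in a common model. Write $\mathcal M\equiv\mathcal N$ at $x$ if the difference is numerically trivial there. These notions do not depend on the model, since $\langle x\rangle$ in a higher model surjects onto $\langle x\rangle$ in a lower one. They are a form of the pointwise semipositivity studied in [CD, GR].

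**Lemma 3.1.**

- *(a) If a model function $g_{\mathcal E}$ vanishes near $x$, then $\mathcal E\equiv0$ at $x$.*

*Hence a PL function $u$ has a well-defined curvature $dd^cu$ at $x$: the class of any vertical $\mathcal E$ with $u=g_{\mathcal E}$ near $x$.*

- *(b) If $x\notin\operatorname{Supp}E$, then $g_{\mathcal E}$ is PL near $x$, and $dd^cg_{\mathcal E}\equiv\mathcal E$ at $x$.*
- *(c) If $dd^cu_1\ge\mathcal M$ and $dd^cu_2\ge\mathcal M$ at $x$, then $dd^c\max(u_1,u_2)\ge\mathcal M$ at $x$.*
- *(d) A PL function agrees with a single model function near any compact subset of its domain.*

*Proof.* (a) By density, there is an effective vertical $\mathcal H$ with $g_{\mathcal H}(x)>0$ and with $g_{\mathcal H}=0$ wherever $g_{\mathcal E}\ne0$. Since $\operatorname{sp}$ is surjective, $\mathcal H$ is disjoint from $\mathcal E^\pm$. Its support contains $\langle x\rangle$.

(b) Writing $E$ as a difference of effective divisors that avoid $x$, we may assume $E$ effective. After subtracting a constant, $g_{\mathcal E}(x)<0$. Then $g_{\mathcal E}=-g_{\mathcal E^-}$ near $x$, the divisor $\mathcal E^-$ is vertical, and $\langle x\rangle$ misses $\mathcal E^+$.

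(c) Let $u_i=g_{\mathcal E_i}$ near $x$, with $\mathcal E_i$ vertical. The maximum corresponds to
$$\mathcal E_2+(\mathcal E_1-\mathcal E_2)^+=\mathcal E_1+(\mathcal E_1-\mathcal E_2)^-.$$
A curve in $\langle x\rangle$ cannot lie in both of the divisors $(\mathcal E_1-\mathcal E_2)^\pm$, so one of them has non-negative degree on it.

(d) Cover a compact neighbourhood $C$ of the given set by finitely many compact sets $C_\alpha$, each inside an open set $W_\alpha$ on which $u$ equals a model function $u_\alpha$. Choose model functions $\eta_\alpha\ge0$ that vanish on $C_\alpha$ and exceed $\sup_C|u-u_\alpha|$ outside $W_\alpha$. Then $u=\max_\alpha(u_\alpha-\eta_\alpha)$ on $C$. ∎

**Lemma 3.2.** *Let $C\subset S$ be a reduced curve and $M$ a $\mathbb Q$-line bundle on $S$. Suppose a model metric on $M|_C$ is $\ge0$ (respectively $\equiv0$) at every point of $C^{\rm an}$. Then it is induced by a model of $M$ that has the same property on a neighbourhood of $C^{\rm an}$ in $S^{\rm an}$.*

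*Proof.* Take any model of $M$. The two metrics on $M|_C$ differ by a model function on $C^{\rm an}$. This is a rational combination of functions $\log|\mathfrak a|$, for vertical ideals $\mathfrak a$ on the closure of $C$ in the model. Lifting these ideals extends the function to $S^{\rm an}$.

So the given metric comes from a model $\mathcal M$ of $M$ on some $\mathcal S$. Let $\mathcal C$ be the closure of $C$ in $\mathcal S$. By Lemma 3.1(a) applied to $C$, the bundle $\mathcal M$ is nef (respectively numerically trivial) on $\mathcal C_k$. The open set $\operatorname{sp}^{-1}(\mathcal C_k)$ is the required neighbourhood. ∎

A model metric on a curve is *flat* if it is $\equiv0$ everywhere. On a smooth geometrically connected projective curve, a flat metric is unique up to a constant.

Every line bundle of degree zero has a flat metric if the curve has good reduction. The same holds if $K$ is algebraically closed and $\dim_{\mathbb Q}\Gamma=1$. In that case one solves the Laplace equation on the skeleton of a semistable model, and the solution has rational slopes because the edge lengths are commensurable (see [Th]).

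**Definition.** Fix an ample line bundle $\omega$ on a model $\mathcal S_0$, with generic fibre $L$. A PL function $u$ is *strictly psh* on an open set if, on each compact subset, $dd^cu\ge\eta\,\omega$ for some rational $\eta>0$.

Theorem B holds for every choice of $\omega$.

## 4. The Levi problem

The first lemma is a variant of a classical argument on divisors with ample normal bundle (compare [Ha, III.4.2]).

**Lemma 4.1.** *Let $P$ be proper over an affine space over $k$. Let $s$ be a section of a line bundle $M$, with zero scheme $Z$, and assume $M|_Z$ is ample. Let $\mathcal F$ be coherent.*

- *(i) The map $s:H^1(P,\mathcal F\otimes M^{n-1})\to H^1(P,\mathcal F\otimes M^n)$ is surjective for $n\gg0$.*
- *(ii) If $P$ is proper over $k$, then $H^1(P\setminus Z,\mathcal F)$ is finite-dimensional, and $P\setminus Z$ is proper over an affine space.*

*Proof.* The kernel and cokernel of $s:\mathcal F\otimes M^{-1}\to\mathcal F$ are coherent sheaves on $Z$. After twisting by $M^n$ with $n\gg0$, they have no higher cohomology. If $J$ is the ideal of $Z$, both maps
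$$H^1(\mathcal F\otimes M^{n-1})\to H^1(J\mathcal F\otimes M^n)\to H^1(\mathcal F\otimes M^n)$$
are therefore surjective. This proves (i).

If $P$ is proper, the dimensions stabilize, so both maps are eventually bijective. The colimit $H^1(P\setminus Z,\mathcal F)$ is then finite-dimensional. Taking $\mathcal F=\mathcal O$, we see that $H^0(P,M^n)\to H^0(Z,M^n)$ is surjective for $n\gg0$. So $M^n$ is generated by $s^n$ and finitely many other sections. They define a map $P\to\mathbb P^r$ under which $P\setminus Z$ is the preimage of $\mathbb A^r$. ∎

**Lemma 4.2.** *Let $\mathcal W$ be a flat, separated, finitely presented $K^\circ$-scheme, and let $M$ be a line bundle with $\dim H^1(\mathcal W_k,M)\le h$. Then every $(h+1)$-dimensional subspace of $H^0(\mathcal W_k,M)$ contains a non-zero element that lifts to the formal completion of $\mathcal W$.*

*Proof.* Choose a finite affine cover. The scheme, the cover and $M$ descend to a finitely generated subring $\Lambda\subset K^\circ$. The ideal $\Lambda\cap\mathfrak m$ is finitely generated, so it lies in $\pi K^\circ$ for some non-zero $\pi\in\mathfrak m$. Hence the field $k_0=\operatorname{Frac}(\Lambda/\Lambda\cap\mathfrak m)$ maps to $K^\circ/\pi$.

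Let $C^\bullet$ be the $\pi$-adically completed Čech complex of $M$. Its terms are torsion-free, and $C^\bullet/\pi=C_0^\bullet\otimes_{k_0}K^\circ/\pi$ for a complex $C_0^\bullet$ of $k_0$-vector spaces. Write
$$C_0^1=dC_0^0\oplus H_0\oplus N_0,$$
where $\dim H_0\le h$ and $d$ is injective on $N_0$.

Lift bases of $H_0$ and $N_0$ to $C^1$. Let $H$ and $N$ be the sets of $K^\circ$-combinations of these lifts with coefficients tending to zero. Successive approximation gives $C^1=dC^0+H+N$. Moreover $d$ is injective on $N$: a relation, divided by a coefficient of maximal absolute value and reduced modulo $\mathfrak m$, would contradict injectivity on $N_0\otimes k$.

Let $x_0,\dots,x_h\in C^0$ lift a basis of the given subspace. For some $\varpi\in\mathfrak m$ we can write
$$dx_\nu=\varpi(dw_\nu+e_\nu+n_\nu),\qquad w_\nu\in C^0,\ e_\nu\in H,\ n_\nu\in N.$$
Since $H$ has rank at most $h$, there are $\lambda_\nu\in K^\circ$, not all in $\mathfrak m$, with $\sum\lambda_\nu e_\nu=0$. Put $x=\sum\lambda_\nu(x_\nu-\varpi w_\nu)$. Then $dx\in N$ and $d(dx)=0$, so $dx=0$. The reduction of $x$ is the required element. ∎

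**Proposition 4.3.** *Let $u=g_{\mathcal U}$ be a model function, defined on a model $\mathcal S$, and let $s<t$ in $\Gamma$. Suppose $\mathcal U$ is ample on $\langle x\rangle\subset\mathcal S_k$ whenever $s<u(x)\le t$. Then there are analytic functions $f_1,\dots,f_r$ on $\{u\le t\}$ that map $\{u\le s\}$ properly to the closed unit polydisc $\mathbb B^r$.*

*Proof.* After scaling, $\mathcal U$ is Cartier, $s=-\log|a|$ and $t=-\log|b|$, with $a,b\in K^\times$. Let $\mathcal T$ be the blow-up of the product of the fractional ideals $\mathcal O(-\mathcal U)+(a)$ and $\mathcal O(-\mathcal U)+(b)$. Over an open set $\operatorname{Spec}A$ on which $\mathcal U$ has equation $e$, it has three charts:
$$A[a/e],\qquad A[e/a,\,b/e],\qquad A[e/b].$$
Define effective Cartier divisors $Z$ and $Z'$ on these charts by the equations $(1,\,e/a,\,e/a)$ and $(1,\,1,\,e/b)$. Put
$$\mathcal V=\mathcal T\setminus Z\ \subset\ \mathcal W=\mathcal T\setminus Z'.$$
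Their formal completions have generic fibres $\{u\le s\}$ and $\{u\le t\}$.

Let $Y\subset\mathcal S_k$ be the closure of the image of $(Z\cap\mathcal W)_k$. Its components have the form $\langle x\rangle$ with $s<u(x)\le t$, so $\mathcal U$ is ample on $Y$. The scheme $Z\cap\mathcal W$ is closed in the second chart, hence affine over $\mathcal S$. On it, $\mathcal O(Z)$ is the pull-back of $\mathcal O(\mathcal U)$. Therefore
$$\mathcal O(Z)\text{ is ample on }(Z\cap\mathcal W)_k.\tag{1}$$

The special fibre of the third chart is open in $\mathcal T_k$ and contains the part of $Z'_k$ over $\operatorname{Spec}A$. It lies inside $Z$, since $b/a\in\mathfrak m$. This has two consequences.

First, the closure of $\mathcal V_k$ misses $Z'$. By (1) and Lemma 4.1(ii), there is a proper map $(z_1,\dots,z_r):\mathcal V_k\to\mathbb A^r_k$.

Second, let $P$ be the scheme-theoretic closure of $\mathcal W_k$. Every component of $P$ that meets $Z'$ has its generic point in $Z\cap\mathcal W$. So the closed immersion $Z'\to\mathcal S$ sends the set $Z'\cap P$ into $Y$. Since $\mathcal O(Z')$ is the pull-back of $\mathcal O(\mathcal U)$ along $Z'$, it is ample on $Z'\cap P$.

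By Lemma 4.1(ii), $\mathcal W_k$ is proper over an affine space and each $H^1(\mathcal W_k,\mathcal O(nZ))$ is finite-dimensional. By (1) and Lemma 4.1(i), these dimensions are bounded, for $n\geq0$, by some $h$.

Now $\mathcal O(\mathcal V_k)=\varinjlim H^0(\mathcal W_k,\mathcal O(nZ))$. Fix $j$. If $z_j,z_j^2,\dots,z_j^{h+1}$ are linearly independent, extend them to sections of one $\mathcal O(nZ)$ and apply Lemma 4.2. This gives a non-constant polynomial $Q_j$, and a formal section $f_j$ of $\mathcal O(nZ)$ on $\mathcal W$, whose reduction on $\mathcal V_k$ is $Q_j(z_j)$. If the powers are dependent, the same holds with $f_j=0$.

Since $Z$ is vertical, the $f_j$ are analytic functions on $\{u\le t\}$. They define a formal morphism $\widehat{\mathcal V}\to\widehat{\mathbb A}^r$ whose special fibre $(Q_j(z_j))_j$ is proper. Its generic fibre is then proper [Te, §4]. ∎

### Proof of Theorem B

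**(c) ⇒ (a).** Let $\varphi$ be the exhaustion. Fix $\gamma\in\Gamma$ with $\gamma>0$, and let $n$ be large. The function $\min(\varphi,(n+3)\gamma)$, extended by $(n+3)\gamma$ outside $\Omega$, is PL on $S^{\rm an}$. By Lemma 3.1(d) it equals $g_{\mathcal E}$ for a vertical divisor $\mathcal E$ on a vertical blow-up $\mathcal S$ of $\mathcal S_0$. There is a rational $\eta>0$ such that $\mathcal E\ge\eta\omega$ on the compact shell
$$\Sigma=\{(n-1)\gamma\le\varphi\le(n+\tfrac52)\gamma\}.$$

The blow-up carries a vertical relatively ample divisor $\mathcal A$. For small rational $\lambda>0$, the class $\omega+\lambda\mathcal A$ is ample. So
$$\mathcal U=\mathcal E+\eta\lambda\mathcal A=(\mathcal E-\eta\omega)+\eta(\omega+\lambda\mathcal A)$$
is ample on $\langle x\rangle$ for every $x\in\Sigma$. Take $\lambda$ so small that $u_n=g_{\mathcal U}$ differs from $g_{\mathcal E}$ by less than $\gamma/3$. Put
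$$V_n=\{u_n\le n\gamma\},\qquad W_n=\{u_n\le(n+2)\gamma\}.$$
Then $W_n\setminus V_n\subset\Sigma$, the $V_n$ exhaust $\Omega$, and $V_n\subset\operatorname{Int}V_{n+1}\subset V_{n+1}\subset W_n$.

Proposition 4.3 gives functions $f_j$ on $W_n$ such that $f:V_n\to\mathbb B^r$ is proper. A fibre over a rigid point is proper over $K$. By the proper mapping theorem and GAGA, it is a closed algebraic subset of $S$. It lies in $\Omega$, so it is finite. Hence $f$ is finite [BGR, 9.6.3], and $V_n$ is affinoid.

Consider the Weierstrass domain $H=\{|f_j|\le1\text{ for all }j\}$ in $V_{n+1}$. The inclusion $V_n\subset H$ is finite, because its composite with $f$ is finite. A finite inclusion of an affinoid domain is a closed immersion [BGR, 7.3.3]. So $\mathcal O(H)\to\mathcal O(V_n)$ is surjective, and $\mathcal O(V_{n+1})\to\mathcal O(V_n)$ has dense image.

**(a) ⇒ (b).** Give $L^{-1}$ the metric defined by $\omega$. By [Ki], it is generated by its analytic sections on $\Omega$, and for $x\notin V_n$ there is $f\in\mathcal O(\Omega)$ with $|f(x)|>\sup_{V_n}|f|$. Multiplying a section by a power of $f$ and a scalar, we obtain a section $\sigma$ with $\|\sigma\|<e^{-n}$ on $V_n$ and $\|\sigma\|(x)>e^n$.

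For each $n\ge0$, finitely many such sections serve for all $x\in V_{n+2}\setminus\operatorname{Int}V_{n+1}$. Add finitely many sections with no common zero on $V_1$. Then $\varphi=\max_\sigma\log\|\sigma\|$ is locally a finite maximum, and it is an exhaustion.

Near a point where $\sigma\ne0$, there is a rational section $\sigma'$, regular and non-zero there, with $|\sigma/\sigma'-1|<1$. Then $\|\sigma\|=\|\sigma'\|$ near that point. By Lemma 3.1(b), $\log\|\sigma\|$ is PL with curvature $\omega$. By Lemma 3.1(c), $dd^c\varphi\ge\omega$.

**(b) ⇒ (c).** Suppose $\Omega$ contains a complete curve $C$. Write $\varphi=g_{\mathcal E}$ near $C^{\rm an}$, with $\mathcal E$ vertical. For some $\eta>0$, the class $\mathcal E-\eta\omega$ has non-negative degree on the special fibre of the closure of $C$. Its degree on the generic fibre is $-\eta\,L\cdot C<0$, a contradiction. ∎

## 5. Ends with $\kappa\ne0$

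In this section $K$ is arbitrary. Let $\Delta=\bigcup D_i$ be a connected null divisor on a surface $S$, as in the introduction. Assume that the $D_i$ are geometrically connected, that the nodes are $K$-rational, and that every line bundle of degree zero on each $D_i$ has a flat metric.

**Proposition 5.1.** *If $\kappa(\Delta)\neq0$, then $\Omega=(S\setminus\Delta)^{\rm an}$ has a PL exhaustion $\varphi\ge0$ that is strictly psh on $\{\varphi>0\}$.*

Near each $D_i$ there is a Green function of $F$ with zero curvature, and these functions disagree by $c_{ij}$ at the nodes. We tilt them so that they can be glued at height $R$. The tilts produce no curvature at order $R^{-1}$. At order $R^{-2}$ they produce a positive term, which comes from $\sum c_{ij}^2$.

*Proof.* Write $F=\sum m_iD_i$ and $d_i=L\cdot D_i$. Write $i\sim j$ if $i\neq j$ and $D_i$ meets $D_j$. Sums over $j$ run over the neighbours of $i$. We use twice the fact that, on a connected graph, the Laplacian $(h_i)\mapsto\big(\sum_jm_im_j(h_i-h_j)\big)_i$ maps onto the vectors of sum zero.

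**Step 1: local data.** By Lemmas 3.2 and 3.1(b), there are Green functions $\rho_i$ of $F$, and $y_{ij}$ of $m_jD_j$ for $j\sim i$, such that near $D_i^{\rm an}$ and off $\Delta$
$$dd^c\rho_i\equiv0,\qquad dd^cy_{ij}\equiv\frac{m_j}{d_i}\,\omega.\tag{2}$$
Indeed, $F$ and $m_jD_j-(m_j/d_i)L$ have degree zero on $D_i$.

We have $c_{ij}=(\rho_i-\rho_j)(p_{ij})\in\Gamma$. Adding constants from $\Gamma$ to the $\rho_i$, we arrange that
$$\sum_jm_jc_{ij}=0\quad\text{for all }i.\tag{3}$$
Since $\kappa\ne0$, some $c_{ij}$ is still non-zero.

Choose a Green function $\tau_j$ of $m_jD_j$, and add a constant to $y_{ij}$ so that $y_{ij}=\tau_j$ near $p_{ij}$. Now subtract one large constant from all the $\tau_j$ and $y_{ij}$. This shrinks the compact neighbourhoods $T_j=\{\tau_j\ge0\}$ of $D_j^{\rm an}$. We may therefore assume the following.

- The identities (2) hold on $T_i\cap\Omega$.
- Distinct $T_i$ and $T_j$ meet only if $i\sim j$, and no three of them meet.
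- On $T_i\cap T_j$ we have $y_{ij}=\tau_j$, the functions $y_{il}$ with $l\ne j$ are constant, and $\rho_i=\tau_i+\tau_j+r_{ij}$ for a constant $r_{ij}$.

Thus $r_{ij}-r_{ji}=c_{ij}$. Put $e_{ij}=\sum_{l\sim i,\,l\ne j}c_{il}\,y_{il}(p_{ij})$.

**Step 2: tilting.** Choose $\gamma>0$ such that
$$\sum_{i\sim j}m_im_j(c_{ij}^2-2\gamma)>0.$$
This is the only use of $\kappa\neq0$. For real numbers $h_i$, define
$$\beta_{ji}=c_{ij}r_{ij}+e_{ji}-e_{ij}+h_i-h_j-\gamma.\tag{4}$$
Then $\beta_{ij}+\beta_{ji}=c_{ij}^2-2\gamma$, so the numbers $b_i=\sum_jm_im_j\beta_{ij}$ have positive sum. Changing $(h_i)$ changes $(b_i)$ by an arbitrary vector of sum zero. Fix $(h_i)$ so that every $b_i$ is positive.

For each large real $R$, choose $\delta_{ij}\in\mathbb Q$ and $t_i\in\Gamma$ with
$$\delta_{ij}=-\frac{c_{ij}}R+\frac{\beta_{ij}}{R^2}+O(R^{-3}),\qquad t_i=R-\frac{h_i}R+O(R^{-2}).$$
Define PL functions on $\Omega$ by
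$$u_i=u_i^R=\rho_i+\sum_j\delta_{ij}\,y_{ij}-t_i.$$
By (2) and (3), on $T_i\cap\Omega$ we have
$$dd^cu_i\equiv\Big(\frac{b_i}{m_id_iR^2}+O(R^{-3})\Big)\,\omega.\tag{5}$$
The coefficient is positive for large $R$.

The functions $y_{ij}$ and $\rho_i-y_{ij}$ are bounded below, so $y_{ij}=O(1+|\rho_i|)$. Fix $\varepsilon\in\Gamma$ with $0<\varepsilon\max|c_{ij}|<\gamma$. Uniformly on $\Omega$,
$$u_i^R=\rho_i-R+O\Big(\frac{1+|\rho_i|}R\Big),\qquad u_i^{R+\varepsilon/2}-u_i^R=-\frac\varepsilon2+O\Big(\frac{1+|\rho_i|}{R^2}\Big).\tag{6}$$

**Step 3: gluing at the nodes.** On $T_i\cap T_j$,
$$u_i=\tau_i+(1+\delta_{ij})\tau_j-\alpha_{ij},\qquad\alpha_{ij}=R-r_{ij}+\frac{e_{ij}-h_i}R+O(R^{-2}),$$
where $\alpha_{ij}$ is a constant. We compute
$$\alpha_{ij}-\alpha_{ji}=-c_{ij}+\frac{e_{ij}-e_{ji}-h_i+h_j}R+O(R^{-2}),$$
$$\delta_{ji}\alpha_{ij}=c_{ij}+\frac{\beta_{ji}-c_{ij}r_{ij}}R+O(R^{-2}).$$
By (4), these two quantities add up to $-\gamma/R+O(R^{-2})$.

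On $T_i\cap\{\tau_j=0\}$ we have $\tau_i=u_i+\alpha_{ij}$, and hence
$$u_j=(1+\delta_{ji})u_i-\frac\gamma R+O(R^{-2}).$$
By the choice of $\varepsilon$, for large $R$ it follows that on this set
$$u_i\le\varepsilon\quad\Longrightarrow\quad u_j<\max(u_i,0).\tag{7}$$

For $z\in\Omega$ define
$$v_R(z)=\min\Big(\varepsilon,\ \max\big(\{0\}\cup\{u_i(z):z\in T_i\}\big)\Big).$$
We claim that, for large $R$, the function $v_R$ is given near each $z$ by the same formula using only the indices $i$ with $\tau_i(z)>0$. We must show that an index $j$ with $\tau_j(z)=0$ can be dropped near $z$.

- If some $\tau_i(z)>0$, then either $u_i(z)>\varepsilon$ or (7) applies. In both cases $u_j$ does not affect $v_R$ near $z$.
- Otherwise $z$ lies in the compact set $\{\tau_i\le0\text{ for all }i\}\subset\Omega$, which does not depend on $R$. There $u_j<0$ by (6).

This proves the claim. So $v_R$ is PL. By (5) and Lemma 3.1(c), it is strictly psh on $\{0<v_R<\varepsilon\}$.

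**Step 4: gluing the levels.** Fix a large $R_0$ and put $w_n=v_{R_0+n\varepsilon/2}$. The estimates (6) give three properties.

- Each $w_n$ equals $\varepsilon$ on a punctured neighbourhood of $\Delta^{\rm an}$.
- On any compact subset of $\Omega$, $w_n=0$ for large $n$.
- If $w_n(z)=\varepsilon$, then $w_{n+1}(z)\ge\varepsilon/4$.

For the last property, use the second estimate in (6) where $\rho_i\le2R$, and the first where $\rho_i>2R$.

Put $\varphi=\max_{n\ge0}5^nw_n$. By the first two properties, it is a PL exhaustion. By the third, the maximum is never attained at an index with $w_n(z)=\varepsilon$. So where $\varphi>0$, it is attained only at indices with $0<w_n(z)<\varepsilon$. By Lemma 3.1(c), $\varphi$ is strictly psh there. ∎

**Lemma 5.2.** *If every connected component of $D$ is null with $\kappa\ne0$, then $\mathcal O(S\setminus D)=K$.*

*Proof.* Suppose $f$ is regular and non-constant. After adding a constant, its zero divisor $P_0$ has no component in $D$. Its polar divisor $P$ is non-zero and supported on $D$, and $P\cdot D_i=P_0\cdot D_i\ge0$ for all $i$.

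We have $P\cdot F=0$ for the divisor $F$ of each connected component, so all these numbers vanish. Hence $P_0$ misses $D$. Along some connected component $\Delta$, the divisor $P$ is therefore a positive multiple of $F$, and $\mathcal O(P)|_\Delta$ is trivial. This forces $\kappa(\Delta)=0$, a contradiction. ∎

### Proof of Theorem A

The divisor $D$ is a triangle of projective lines of self-intersection $-2$. It is null, with $F=D$, and it satisfies the assumptions of this section.

On the lines $x=0$, $y=0$ and $z=0$, the bundle $\mathcal O(D)$ is trivialized by the cubics
$$\prod_{i=1}^3(z-a_iy),\qquad\prod_{i=4}^6(x-a_iz),\qquad\prod_{i=7}^9(y-a_ix).$$
Giving these sections norm one defines flat metrics. At the three vertices, the ratios of consecutive sections are $-a_4a_5a_6$, $-a_7a_8a_9$ and $-a_1a_2a_3$. So $\kappa$ takes the value $\pm\log|a_1\cdots a_9|\ne0$ on the cycle.

Suppose $X$ contains a complete curve. It is not exceptional, since the exceptional curves meet $D$. Its image is then a plane curve $G=0$, of some degree $d\geq1$, that meets the triangle only at the nine points, with multiplicities $n_i$.

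Restrict $G$ to the three lines and compare the coefficients of $x^d$, $y^d$ and $z^d$. This gives $\prod_i(-a_i)^{n_i}=1$, with $\sum n_i=3d$, which contradicts multiplicative independence.

So $X$ contains no complete curve. Proposition 5.1 and Theorem B show that $X^{\rm an}$ is Stein, and Lemma 5.2 gives $\mathcal O(X)=K$. ∎

### Proof of the Corollary

Let $X$ be as in Theorem A, and take $L$ very ample on $S$. Coherent sheaves on $X^{\rm an}$ have no higher cohomology [Ki]. So extensions of vector bundles, and torsors under vector bundles, split analytically.

(1) Following Neeman, let $N$ be the complement of the zero section in $L^{-1}|_X$. It is open in the affine cone over $S$, hence quasi-affine. It is not affine: otherwise invariant functions would separate the $\mathbb G_m$-orbits, which are closed, whereas $\mathcal O(X)=K$.

A surjection $\mathcal O^m\to L$ splits on $X^{\rm an}$, so $L\oplus L^{-1}$ is analytically a summand of a trivial bundle. Since $N$ is closed in the total space of $L\oplus L^{-1}$, the space $N^{\rm an}$ is closed in $(X\times\mathbb A^{2m})^{\rm an}$. It is therefore Stein.

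(2) By Jouanolou's device [Jo], there is a torsor $X'\to X$ under a vector bundle $E_1$, with $X'$ affine. Choose an exact sequence of vector bundles
$$0\to E_1\to E\to E_2\to0,\qquad E=(L^m)^{\oplus r},\quad m>0.$$
The variety $X'\times_X\operatorname{Tot}(E_2)$ is affine, and it is analytically isomorphic to $\operatorname{Tot}(E)$.

The divisor $D$ is nef, and $D\cdot(lD-nL)<0$ for all $l$ and all $n>0$. So $H^0(X,L^{-n})=0$ for $n>0$, and all regular functions on $\operatorname{Tot}(E)$ are constant. ∎

## 6. The other ends, and the classification

We now make the assumptions of Theorem C.

**Proposition 6.1.** *Let $\Delta$ be a connected component of $D$ that is negative, or null with $\kappa=0$. If some $f\in\mathcal O(X^{\rm an})$ is unbounded near $\Delta$, then $X$ contains infinitely many complete curves.*

*Proof.* **Step 1: a concave Green function.** The bundle $\mathcal O(-F)|_\Delta$ has a model metric that is everywhere $\ge0$. In the negative case this holds because the bundle is ample.

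In the null case, rescale the flat metrics so that they agree at the nodes. Model functions are constant near the nodes, so the glued metric differs from a model metric by a PL function on $\Delta^{\rm an}$. By Lemma 3.1(d) it is itself a model metric, and it is flat.

By Lemma 3.2, $F$ therefore has a Green function $g=g_{\mathcal F}$ with $\mathcal F\le0$ on a neighbourhood $U$ of $\Delta^{\rm an}$.

**Step 2: a compact domain.** Let $g'=g_{\mathcal F'}$ be a Green function of $D\setminus\Delta$, with $g'=0$ if $D=\Delta$. Choose $b\in\Gamma$ larger than the maximum of $g'$ on $\Delta^{\rm an}$. Then $Q=\{g'=b\}$ is a compact, possibly empty, subset of $X^{\rm an}$.

Fix $x_0\in X^{\rm an}$. Choose $x_1$ with $g'(x_1)<b$ and $|f(x_1)|>\max_{Q\cup\{x_0\}}|f|$. Follow a path in $X^{\rm an}$ from $x_1$ to $x_0$, stopping if it reaches $Q$. Choose $t\in\Gamma$ so large that $g<t$ on this path and $\{g>t\}\subset U$.

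Let $V$ be the connected component of $\{g\le t,\ g'\le b\}$ that contains the path. Scale $f$ so that $\max_V|f|=1$. Then $|f|<1$ on $Q$ and at the end of the path.

On a sufficiently high model, the divisors $Z=(\mathcal F-t)^+$ and $Z'=(\mathcal F'-b)^+$ are defined; here a constant stands for the vertical divisor having it as Green function. We may also assume that $V=\operatorname{sp}^{-1}(V_0)$ for a connected component $V_0$ of $\mathcal S_k\setminus(Z\cup Z')$, and that $f$ extends formally, with reduction $\bar f:V_0\to\mathbb A^1_k$. The function $\bar f$ vanishes somewhere but not everywhere, so it is non-constant on some irreducible component.

**Step 3: the general fibres of $\bar f$ are complete.** Let $Y=\langle y\rangle$ be the closure of any component on which $\bar f$ is non-constant. It is a projective surface. Since $|f(y)|=1$, we have $g'(y)<b$. So $Y$ misses $Z'$, and $Y\cap V_0=Y\setminus Z$.

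Every curve in $Y\cap Z$ has the form $\langle x\rangle$ with $g(x)>t$. At such a point $Z\equiv\mathcal F\le0$. So $Z$ has non-positive degree on every curve in $Y\cap Z$.

Pass to the normalized graph of $\bar f$ over $Y$, and let $\Phi_\lambda$, for $\lambda\in\mathbb P^1(k)$, be the fibres of $\bar f$ on it. The fibre $\Phi_\infty$ lies over $Z$, so
$$Z\cdot\Phi_\lambda=Z\cdot\Phi_\infty\le0.$$
For all but finitely many $\lambda$, the fibre $\Phi_\lambda$ has no component lying over $Z$. It is then disjoint from the preimage of $Z$. Hence $\bar f:V_0\to\mathbb A^1_k$ is proper over a non-empty open set $B_0$.

**Step 4: lifting the fibres.** By [Te, §4], $f:V\to\mathbb B^1$ is proper over the connected affinoid $B=\operatorname{sp}^{-1}(B_0)$. Its image in $B$ is Zariski closed and contains the Gauss point $f(y)$, so it is all of $B$.

For each $a\in B(K)$, the fibre $V\cap f^{-1}(a)$ is thus non-empty, proper and of positive dimension. By GAGA it contains a complete algebraic curve. These curves lie in $X$ and are pairwise disjoint. ∎

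### Proof of Theorem C

(1) Suppose $X^{\rm an}$ is Stein. It contains no complete curve. In a closed embedding into affine space, some coordinate is unbounded near any given $\Delta$. By Proposition 6.1, every $\Delta$ is positive, or null with $\kappa\ne0$. If one of them is positive, the Hodge index theorem makes any other one negative, so $D$ is connected.

Conversely, suppose $X$ contains no complete curve. If $D$ is connected and positive, then $F$ is ample by Nakai's criterion, and $X$ is affine.

If every $\Delta$ is null with $\kappa\ne0$, take the maximum of the functions given by Proposition 5.1. It is a PL exhaustion of $X^{\rm an}$ that is strictly psh outside a compact set. So $X^{\rm an}$ is Stein by Theorem B, and $\mathcal O(X)=K$ by Lemma 5.2.

(2) By Proposition 6.1, every analytic function on $X^{\rm an}$ is bounded near $D$. By the Riemann extension theorem [Ba], it extends to the proper normal space $S^{\rm an}$. It is therefore constant. ∎
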